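\documentclass[reqno,11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{mathptmx,amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theoremx}{Theorem}
\renewcommand{\theTheoremx}{\Alph{Theoremx}}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
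\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Fano manifolds are separably uniruled in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field whose characteristic exceeds a constant depending only on $n$. We prove that every smooth Fano $n$-fold over $k$ contains a free rational curve of bounded degree. We also prove that the smooth Fano $n$-folds of Picard number one over $k$ are separably rationally connected, form a bounded family, and lift to characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

We study whether two basic theorems on complex Fano manifolds remain true in characteristic $p$ when $p$ is large compared with the dimension alone. Recall that a nonconstant morphism $f\colon\PP^1\to X$ to a smooth variety is \emph{free} if $f^*T_X$ is globally generated, and \emph{very free} if $f^*T_X$ is ample. The two statements in question, for a smooth Fano variety $X$ of dimension $n$, are the following.

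\begin{enumerate}[label=(\Roman*)]
\item $X$ contains a free rational curve, and even a very free one. Equivalently, $X$ is separably uniruled, and even separably rationally connected.\label{I}
\item $X$ belongs to a bounded family which depends only on $n$.\label{II}
\end{enumerate}

In characteristic zero, \ref{I} follows from the rational curves constructed by Mori, Campana, and Koll\'ar--Miyaoka--Mori, together with generic smoothness \cite{Cam92,KMM92}. Statement \ref{II} was proved for Picard number one by Nadel and Campana \cite{Nad91,Cam91}, and in general in \cite{KMM92}. These proofs of \ref{II} depend on free curves.

In characteristic $p$ the rational curves still exist, but generic smoothness fails, and Koll\'ar asked whether \ref{I} holds \cite[IV.1.10.1]{Kol96}. It does for general complete intersections \cite{Zhu24,CZ14}, and for complete intersections of index at least two whose degrees are less than $p$ \cite{STZ22}; see also \cite{She10,Tia15}. Waldron and Witaszek recently found a smooth Fano fourfold in characteristic two with no free rational curve \cite{WW26}, so some restriction on $p$ is needed. Reduction from characteristic zero gives \ref{I} for large $p$ within any one bounded family, but using this to bound $p$ in terms of $n$ would presuppose \ref{II}. Our first theorem provides such a bound for the existence of free curves.

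\begin{Theoremx}\label{thmA}
For all positive integers $n$ and $a$ there exist integers $p_0$ and $d$ with the following property. Let $X$ be a normal projective variety of dimension $n$ over an algebraically closed field of characteristic $p\geq p_0$, and let $L$ be an ample line bundle with $L^n\leq a\,(-K_X\cdot L^{n-1})$. Then there are a variety $M$ and a dominant separable morphism $M\times\PP^1\to X$ which is nonconstant of $L$-degree at most $d$ on each fiber over $M$.

In particular, once $p$ exceeds a constant depending only on $n$, every smooth Fano $n$-fold contains a free rational curve whose anticanonical degree is bounded in terms of $n$.
\end{Theoremx}

The constant $p_0$ must tend to infinity with $n$, even for $a=1$. Indeed, Koll\'ar's inseparable cyclic covers give normal Gorenstein Fano varieties in every characteristic which are not separably uniruled \cite[V.5]{Kol96}.

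To prove Theorem~\ref{thmA} we divide $X$ by the most positive part of its tangent sheaf, and repeat this indefinitely. Counting sections shows that the resulting tower of purely inseparable quotients comes from a rational fibration whose generic fiber $Z$ has bounded volume and is geometrically covered by rational curves of bounded degree. This alone gives no free curves: $Z$ is defined over an imperfect field, and it could be a regular curve of large genus whose geometric normalization is $\PP^1$. We exclude such behavior with the Frobenius trace, which yields a birational model of $Z$ of bounded degree \emph{over that imperfect field}. Generic smoothness does hold for varieties of bounded degree when $p$ is large.

For Picard number one, a free curve of bounded degree leads to both statements in full.

\begin{Theoremx}\label{thmB}
For every $n$ there exist integers $p_0$ and $d$ such that every smooth Fano $n$-fold $X$ of Picard number one over an algebraically closed field $k$ of characteristic $p\geq p_0$ has the following properties.
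\begin{enumerate}[label=(\alph*)]
\item Every closed point of $X$ lies on a very free rational curve of anticanonical degree at most $d$.
\item $X$ embeds in $\PP^d_k$ as a subvariety of degree at most $d$.
\item $X$ lifts to a smooth projective scheme over $W(k)$, and Kodaira--Akizuki--Nakano vanishing holds on $X$.
\end{enumerate}
\end{Theoremx}

Previously, boundedness was available for smooth Fano threefolds through their classification \cite{SB97,Tan26}; see also \cite{Jia26} for threefolds of Fano type in large characteristic. In arbitrary dimension it is known for globally $F$-regular Fano varieties whose global $F$-signature is bounded away from zero \cite{Eff26}. To our knowledge, for $n\geq4$ there was no positive characteristic in which all smooth Fano $n$-folds of Picard number one were known to be separably uniruled, or to have bounded volume. We do not prove boundedness or the existence of very free curves for higher Picard number, we say nothing about \ref{II} for small $p$, and our $p_0$ is not explicit.

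Several ingredients have precedents. Quotients by positive subsheaves of $T_X$ are used by Miyaoka and Langer \cite{Miy87,Lan15}. Shen iterates quotients by foliations defined by free curves \cite{She10}, and Grabowski develops the general relation between towers and fibrations \cite{Gra25}. Proving algebraicity of a positive foliation by counting jets is the method of Bogomolov--McQuillan and Bost \cite{BM16,Bos01}. Our use of the trace to separate points follows Musta\c{t}\u{a}--Schwede \cite{MS14}. The passage from birational boundedness to boundedness through canonical models follows Hacon--McKernan--Xu \cite{HMX14}.

Theorem~\ref{thmA} is proved in Section~\ref{sec:free} and Theorem~\ref{thmB} in Section~\ref{sec:one}.

\section{Preliminaries}

Throughout, $k$ is algebraically closed of characteristic $p>0$ and $q$ denotes a power of $p$. We let $X$ be a normal projective variety of dimension $n$ over $k$, with function field $K$ and an ample line bundle $L$.

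\subsection{Slopes}
A field $K'$ with $K^q\subseteq K'\subseteq K^{1/q}$ determines a normal projective variety $Y$ with the same underlying space as $X$, whose structure sheaf is the integral closure of $\cO_X^q$ in $K'$. We call $Y$ a \emph{model}, and write $Y^p$ and $Y^{1/p}$ for the models with fields $K'^p$ and $K'^{1/p}$. A \emph{bundle} on $Y$ is a locally free sheaf defined outside a closed set of codimension at least two. All statements about bundles are made modulo such sets, so subbundles correspond to subspaces of the generic fiber.

Fix a real number $\ell>0$. For a bundle $\cE$ on $Y$, choose a model $W$ covering both $X$ and $Y$, and put
\[
\deg\cE=\ell\cdot\frac{c_1(\cE_W)\cdot L_W^{n-1}}{L_W^n}.
\]
Thus $\deg L=\ell$. Pullback between models preserves degrees and is often omitted from the notation. Pullback by the absolute Frobenius $F$ multiplies degrees by $p$.

On some model $Y^{1/q}$, the Harder--Narasimhan filtration of $\cE$ has strongly semistable quotients. Moreover, tensor products of strongly semistable bundles are strongly semistable. For these two theorems see \cite[Theorems 2.7 and 6.1]{Lan04} and \cite{RR84}, and see \cite{Lan15} for the setting of normal varieties. The \emph{slopes} of $\cE$ are the slopes of these quotients, each repeated as many times as the rank of the quotient. We denote the largest by $\mu^+(\cE)$ and the smallest by $\mu^-(\cE)$. We use the following consequences.

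\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} The sum of the $i$ largest slopes of $\cE$ is the maximal degree of a rank $i$ subsheaf of a pullback of $\cE$ to a model. Hence, if $\cE$ is filtered by subbundles, passing to the associated graded bundle can only increase the sum of the $i$ largest slopes and decrease the sum of the $i$ smallest.
\item\label{S2} If $\mu^-(\cE)>\mu^+(\cE')$, then $\Hom(\cE,\cE')=0$. If there is a generically surjective map $\cE\to\cE'$, then $\mu^-(\cE')\geq\mu^-(\cE)$.
\item\label{S3} The slopes of $\cE\otimes\cE'$ are the sums of a slope of $\cE$ and a slope of $\cE'$.
\item\label{S4} Let $\bigoplus_d\tau^d(\cE)$ be the quotient of $\Sym\cE$ by the ideal generated by $p$th powers of sections of $\cE$. If $\cE$ has slopes $\mu_1,\dots,\mu_r$, then this bundle has slopes $\sum c_i\mu_i$, where $0\leq c_i<p$.
\end{enumerate}
For \ref{S4}, note that $\tau^d(\cE)$ is a quotient of $\cE^{\otimes d}$ and embeds in it by symmetrization. It is therefore strongly semistable when $\cE$ is, and the general case follows by filtering $\cE$.

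\subsection{Foliations}
A \emph{foliation} on a model $Y$ is a subbundle $\cG\subseteq T_Y$ closed under brackets and $p$th powers. The functions annihilated by $\cG$ define a model $Y'=Y/\cG$, and $Y\to Y'$ has degree $p^{\operatorname{rank}\cG}$. Writing $\cQ=T_Y/\cG$, there is an exact sequence of bundles on $Y$
\begin{equation}\label{eq:ekedahl}
0\longrightarrow\cQ\longrightarrow T_{Y'}\longrightarrow F^*\cG\longrightarrow0.
\end{equation}
Here $\cQ$ is the pullback of the foliation on $Y'$ whose quotient is $Y^p$. Also, the powers of the ideal of the diagonal filter $\cO_Y\otimes_{\cO_{Y'}}\cO_Y$ with quotients $\tau^d(\cG^\vee)$. These facts are checked in local coordinates in which $\cG$ is spanned by some of the partial derivatives; see \cite{Eke87}.

Suppose that $\pi$ is a composite of successive quotients by foliations $\cG_0,\dots,\cG_{e-1}$, and that $\cM$ is a bundle of rank one on its source. We apply the diagonal filtration to the last quotient, then to the one before it, and so on. This filters $\pi^*\pi_*\cM$ with quotients
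\begin{equation}\label{eq:filtration}
\cM\otimes\tau^{d_0}(\cG_0^\vee)\otimes\cdots\otimes\tau^{d_{e-1}}(\cG_{e-1}^\vee),
\end{equation}
ordered lexicographically by $(d_{e-1},\dots,d_0)$.

\begin{lemma}\label{lem:gap}
Let $Y$ be a model with $\mu^-(T_Y)>-p$. Let $t\geq1$, and suppose that $T_Y$ has no slope in the open interval $(t-1,t)$. Then there is a foliation on $Y$ whose slopes are exactly the slopes of $T_Y$ that are at least $t$, and whose quotient has the remaining slopes.
\end{lemma}

\begin{proof}
Let $\cG$ be the corresponding step of the Harder--Narasimhan filtration of $T_Y$ on $Y^{1/q}$, for $q\gg0$. Choose $j\geq 0$ minimal such that $\cG$ is defined on $W=Y^{1/p^j}$. If $j\geq1$, then by Cartier descent $\cG$ is not preserved by the canonical connection on the pullback of $T_Y$ to $W$. We get a nonzero map $\cG\to(T_Y/\cG)\otimes\Omega_W$. This contradicts \ref{S2} and \ref{S3}, because $\mu^+(\Omega_W)=\mu^+(\Omega_Y)/p^j<1$. Hence $j=0$. The map $\cG\otimes\cG\to T_Y/\cG$ induced by the bracket vanishes by \ref{S2} and \ref{S3}. So does the map $F^*\cG\to T_Y/\cG$ induced by the $p$th power.
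\end{proof}

\subsection{Leading exponents and the Frobenius trace}\label{sub:trace}
Order $\NN^r$ first by total degree $|b|$ and then lexicographically, and put $\one=(1,\dots,1)$. Let $Z$ be a geometrically integral projective variety of dimension $r$ over a field, with an ample line bundle $L$, a smooth rational point $x$, and local coordinates at $x$. The \emph{leading exponent} $b$ of a nonzero section is the least exponent in its expansion at $x$, so $|b|$ is its multiplicity. A finite-dimensional space $V$ of sections has exactly $\dim V$ leading exponents, and we write $\Gamma(V)$ for this set.

The Okounkov body $\Delta_x$ is the closure of $\bigcup_m\frac1m\Gamma(H^0(L^m))$. It is a convex body of volume $L^r/r!$ containing the origin. Given a compact subset of its interior, for $m\gg0$ all points of $\frac1m\Z^r$ in that subset lie in $\frac1m\Gamma(H^0(L^m))$; see \cite[\S1]{KK12} and \cite[\S2]{LM09}. A convex set with bounded diameter and volume bounded below contains a ball of radius bounded below. So for each $t>0$ there is an integer $m_1=m_1(n,t)$ such that, for $r\leq n$,
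\begin{equation}\label{eq:lattice}
\operatorname{vol}\bigl(\Delta_x\cap\{|b|\leq t\}\bigr)\geq\frac1{2\cdot r!}
\quad\Longrightarrow\quad
\text{the interior of $m_1\Delta_x$ meets $\Z^r$.}
\end{equation}

Now let $k\subseteq E\subseteq K$ be a subfield. Its \emph{generic fiber} $Z$ is the scheme-theoretic image of $\Spec K\to X_E$. This is an integral projective $E$-scheme with function field $K$. For $m\gg0$ we have $H^0(Z,L^m)=E\cdot H^0(X,L^m)$, the span being taken among rational sections of $L^m$. Suppose that $Z$ is geometrically integral of dimension $r\geq1$, and choose a separating transcendence basis $z_1,\dots,z_r$ of $K/E$. At the tautological point of $Z_K$ we use the coordinates $u_i=1\otimes z_i-z_i\otimes1$. The expansion of $g\in K$ there is $\sum_bD_b(g)u^b$, where the $D_b$ are the Hasse derivatives. We denote the Okounkov body at this point by $\Delta(Z)$. For an $E$-space $V$ of rational sections, $\Gamma(V)$ means $\Gamma(K\otimes_EV)$ at this point.

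For $q=p^j$, let $\Tr^j\colon F^j_*\omega_X\to\omega_X$ be the trace. In local coordinates $y$ at a smooth point, it sends $y^{qb-\one}dy$ to $y^{b-\one}dy$ and annihilates all other monomials. Define an $E$-space of rational sections of $\omega_X\otimes L^m$ by
\[
V_m=\sum_{j\geq1}\Tr^j\bigl(E\cdot H^0(X,\omega_X\otimes L^{p^jm})\bigr).
\]

\begin{proposition}\label{prop:birational}
Suppose that $Z$ is geometrically integral of dimension $r\geq1$, and that $\Delta(Z)\cap\{|b|\leq t\}$ has volume at least $1/(2\cdot r!)$. If $m>5(n+1)m_1(n,t)$, then ratios of elements of $V_m$ generate $K$ over $E$.
\end{proposition}

\begin{proof}
We first recall an argument of F.~K.~Schmidt; compare \cite[\S1]{SV86}. For a finite-dimensional $E$-space $V\subseteq K$, we have $c\notin\Gamma(V)$ exactly when $D_c|_V$ is a $K$-linear combination of the $D_{c'}|_V$ with $c'<c$. Applying $D_{b-c}$ to such a relation expresses $\binom bcD_b|_V$ in terms of the $D_{b'}|_V$ with $b'<b$. Hence $b\in\Gamma(V)$ and $\binom bc\not\equiv0\bmod p$ imply $c\in\Gamma(V)$.

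By \eqref{eq:lattice} there is a lattice point $b$ in the interior of $m_1\Delta(Z)$. For $q\gg0$ we then have $qb-\one\in\Gamma(H^0(Z,L^{m_1q}))$. By Lucas's theorem and the previous paragraph, this set contains every $c$ with $|c|<q$. So $L^{m_1q}$ separates $(q-1)$-jets at the generic point, and therefore on a dense smooth open set $Z^\circ\subseteq Z$. The Seshadri constant of $L$ at each geometric point of $Z^\circ$ is thus at least $1/(2m_1)$. Shrinking $Z^\circ$, we may assume that it is a localization of a smooth open subset of $X$, and that some $\sigma\in H^0(X,\omega_X\otimes L^l)$ vanishes nowhere on it.

Let $x\neq y$ be points of $Z^\circ$ rational over a finite separable extension $E'/E$, and put $\fa=\fm_x^2\cap\fm_y$. Blow up both points, with exceptional divisors $G_x$ and $G_y$. The class $4m_1L-G_x-G_y$ is a sum of two nef classes, so $5m_1L-G_x-G_y$ is ample. Now let $q=p^j$ be sufficiently large. By Fujita vanishing, sections of $L^{qm-l}$ on $Z_{E'}$ have arbitrary expansions modulo $\fm_x^{(r+1)q}\cap\fm_y^{(r+1)q}$, an ideal contained in $\fa^{[q]}$. Multiplying by $\sigma$, we find that $E'\cdot H^0(X,\omega_X\otimes L^{qm})$ surjects onto $(\omega_X\otimes L^{qm})/\fa^{[q]}$.

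The trace is surjective on the smooth locus, commutes with \'etale base change, and carries $\fa^{[q]}\omega_X$ into $\fa\,\omega_X$. Since $E'=E'^qE$, we conclude that
\begin{equation}\label{eq:separate}
E'\otimes_EV_m\longrightarrow(\omega_X\otimes L^m)/\fa\quad\text{is surjective.}
\end{equation}

Let $K'$ be the field generated over $E$ by the ratios, and choose $0\neq s_0\in V_m$. Shrink $Z^\circ$ so that $s_0$ has no zeros and so that there is a faithfully flat morphism $Z^\circ\to Z'$ onto an $E$-variety with function field $K'$. Every $s/s_0$ with $s\in V_m$ is regular on $Z^\circ$, and hence on $Z'$. By \eqref{eq:separate}, this morphism is unramified and injective on points over the separable closure of $E$. It is therefore generically \'etale of degree one.
\end{proof}

\subsection{Spreading out}
Geometrically integral subvarieties of $\PP^d$ of degree at most $d$, over arbitrary fields, have finitely many Hilbert polynomials \cite[Corollaire 6.11]{Kle71}. They are thus parametrized by a scheme $S_d$ of finite type over $\Z$. To prove a statement about their members in all large characteristics, it suffices by noetherian induction to prove it over a dense open subset of each integral locally closed $S\subseteq S_d$ dominating $\Spec\Z$.

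\begin{lemma}\label{lem:separable}
Fix $d$ and $i\in\{1,2\}$, and let $E$ be a field whose characteristic is sufficiently large in terms of $d$. Let $Z\subseteq\PP^d_E$ be geometrically integral of degree at most $d$, and let $H$ be the scheme of nonconstant morphisms $\PP^1\to Z$ of degree at most $d$. If the evaluation $H\times(\PP^1)^i\to Z^i$ is dominant, then there is a smooth $E$-variety $M\to H$ such that $M\times(\PP^1)^i\to Z^i$ is dominant and separable.
\end{lemma}

\begin{proof}
Dominance is a constructible condition, so we may assume that it holds at all points of $S$. Over the generic point of $S$, take for $M$ the smooth locus of a dominating component of $H_{\mathrm{red}}$. Since the characteristic is zero, the evaluation is smooth on a nonempty open subset of $M\times(\PP^1)^i$. These data spread out over a dense open subset of $S$.
\end{proof}

Let $\Lambda$ be a linear system without fixed components on a smooth variety $X$. Recall that $(X,\gamma\Lambda)$ is \emph{canonical} if $K_{X'}+\gamma\Lambda'-g^*(K_X+\gamma\Lambda)$ is effective for every proper birational morphism $g\colon X'\to X$ with $X'$ normal, where $\Lambda'$ is the strict transform.

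\begin{lemma}\label{lem:canonical}
Given positive integers $c$ and $d$, there is an integer $d'$ such that the following holds for $p$ sufficiently large. Let $X$ be smooth, and let $\Lambda$ be a linear system without fixed components which maps $X$ birationally onto a variety $X'\subseteq\PP^d$ of degree at most $d$. Suppose that $(X,\frac1c\Lambda)$ is canonical, and that $K_X+\frac1c\Lambda$ and $K_X+\frac1{2c}\Lambda$ are ample. Then $X$ embeds in $\PP^{d'}$ with degree at most $d'$.
\end{lemma}

\begin{proof}
We are free to shrink $S$ and to replace it by a finite cover. By resolution of singularities in characteristic zero, we may assume that the family over $S$ has a simultaneous projective resolution $W\to S$. Let $H$ be the pullback of the hyperplane system. Suppose that $X'$ is the fiber over a geometric point $s$. For $\gamma\leq1/c$ both $(X,\gamma\Lambda)$ and $(W_s,\gamma H)$ are canonical. Comparing them on the normalized graph shows that $K_X+\gamma\Lambda$ and $K_{W_s}+\gamma H$ have the same section ring in sufficiently divisible degrees.

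Suppose that $K_W+\frac1{2c}H$ is not pseudoeffective on the geometric generic fiber. Then it is negative on a covering family of curves \cite{BDPP13}. This family spreads out, so no $X$ as in the statement occurs over a dense open subset of $S$.

Otherwise $K_W+\frac1cH$ is big on that fiber. Since $H$ is base point free, $\frac1cH$ is $\Q$-linearly equivalent to a klt boundary, and the canonical model exists by \cite{BCHM10}. After replacing $W$ by a higher resolution, we obtain a birational morphism $g$ from that fiber to a normal projective variety $Y$ with $K_W+\frac1cH\sim_\Q g^*A+G$. Here $A$ is ample, and $G$ is effective and $g$-exceptional. All of these properties spread out to the geometric fibers over a dense open subset of $S$. Taking $\operatorname{Proj}$ of the section rings gives $X\cong Y_s$, and the varieties $Y_s$ are fibers of one projective family.
\end{proof}

\section{The construction of free curves}\label{sec:free}

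Let $X$, $L$, and $a$ be as in Theorem~\ref{thmA}. In this section \emph{bounded} means bounded in terms of $n$ and $a$.

\begin{notation}
Since $\deg T_X\geq\ell/a>0$, we can choose $\ell$ so that $\mu^+(T_X)=n$. Then $\mu^-(T_X)\geq-n^2$ and $\ell\leq an^2$. Put
\[
\lambda=an^2,\qquad\theta=3\cdot n!\,(4n\lambda)^n,\qquad D=n^3+2n\theta.
\]
We assume from now on that $p\geq4D$.
\end{notation}

\subsection{A tower of quotients}
Starting with $Y_0=X$, we construct models $Y_e$ with $\mu^-(T_{Y_e})\geq-n^2$.

Let $t_0$ be the largest slope of $T_X$ for which $(t_0-1,t_0)$ contains no slope. There are $n$ slopes and the largest is $n$, so $t_0\geq1$. For $e\geq1$, choose $t_e\in\{\theta+1,\dots,\theta+n+1\}$ such that $(t_e-1,t_e)$ contains no slope of $T_{Y_e}$. In either case, Lemma~\ref{lem:gap} gives a foliation $\cG_e$ carrying the slopes that are at least $t_e$. Set
\[
Y_{e+1}=Y_e/\cG_e,\qquad\cQ_e=T_{Y_e}/\cG_e,\qquad r_e=\operatorname{rank}\cG_e.
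\]
By \eqref{eq:ekedahl} and \ref{S1} we have $\mu^-(T_{Y_{e+1}})\geq-n^2$, so the construction continues. For every $e$,
\begin{equation}\label{eq:Q}
\text{the slopes of $\cQ_e$ lie in }[-n^2,\,2\theta].
\end{equation}
Write $\pi_e\colon X\to Y_e$ for the projection and $K_e\subseteq K$ for the function field of $Y_e$. For $1\leq i\leq r_e$, let $\sigma_{e,i}$ be the sum of the slopes of $\cG_e$ with the $i-1$ largest omitted.

\begin{lemma}\label{lem:growth}
We have $r_{e+1}\geq r_e$, and $\sigma_{e+1,i}\geq p\,\sigma_{e,i}-D$ for $1\leq i\leq r_e$.
\end{lemma}

\begin{proof}
By \eqref{eq:ekedahl}, \eqref{eq:Q}, and \ref{S1}, the sum of the $n-i+1$ smallest slopes of $T_{Y_{e+1}}$ is at least $p\sigma_{e,i}-n^3$. This exceeds $2n\theta$. Taking $i=r_e$, we see that the $r_e$th largest slope of $T_{Y_{e+1}}$ exceeds $2\theta$, whence $r_{e+1}\geq r_e$. The sum in question therefore equals $\sigma_{e+1,i}+\deg\cQ_{e+1}$, and $\deg\cQ_{e+1}\leq2n\theta$.
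\end{proof}

Let $r\geq1$ be the eventual value of $r_e$. Put $E=\bigcap_eK_e$, and let $Z$ be the generic fiber of $E\subseteq K$. We chose the thresholds $t_e$ with $e\geq1$ so large that any increase in $r_e$ would force the volume of $Z$ below one.

\begin{proposition}\label{prop:algebraic}
The scheme $Z$ is geometrically integral of dimension $r$. For every $e\geq0$ we have
\[
r_e=r,\qquad K_e=EK^{p^e},\qquad\mu^-(\cG_e)\geq p^e/2.
\]
\end{proposition}

\begin{proof}
For $1\leq i\leq r$, let $e_i$ be the least $e$ with $r_e\geq i$. Put $\beta_i=1$ if $e_i=0$, and $\beta_i=\theta$ otherwise. Then $\sigma_{e_i,i}\geq\beta_i$, and Lemma~\ref{lem:growth} gives, for $e\geq e_i$,
\begin{equation}\label{eq:growth}
\sigma_{e,i}\geq p^{e-e_i}\Bigl(\beta_i-\frac D{p-1}\Bigr)\geq\tfrac12\beta_ip^{e-e_i}.
\end{equation}
The $i$th largest slope $\mu_{e,i}$ of $\cG_e$ is at least $\sigma_{e,i}/n$.

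By \ref{S3} and \ref{S4}, the graded bundle \eqref{eq:filtration} of $\pi_e^*\pi_{e*}L^m$ has slopes $m\ell-w$, where the \emph{weights} $w$ are the sums $\sum_{j<e}\sum_{i\leq r_j}c_{j,i}\mu_{j,i}$ with $0\leq c_{j,i}<p$. The integers $c_i=\sum_jc_{j,i}p^{j-e_i}$ determine all the $c_{j,i}$, and $w\geq\sum_i\beta_ic_i/(2n)$. So the number of weights at most $2m\lambda$, counted with multiplicity, is at most $\prod_i(1+4n\lambda m/\beta_i)$.

The global sections of $L^m$ generate a subsheaf of $\pi_e^*\pi_{e*}L^m$ of nonnegative degree and of rank $h=\dim_{K_e}K_e\cdot H^0(X,L^m)$. By \ref{S1}, the $h$ smallest weights have average at most $m\lambda$. At least half of them are therefore at most $2m\lambda$, and so
\begin{equation}\label{eq:count}
\dim_{K_e}K_e\cdot H^0(X,L^m)\leq2\prod_{i=1}^r\Bigl(1+\frac{4n\lambda m}{\beta_i}\Bigr).
\end{equation}

Elements $g_1,\dots,g_N$ of $K$ that are linearly independent over $E$ remain so over $K_e$ for $e\gg0$. Indeed, the subspaces of $K^N$ spanned by their $K_e$-linear relations decrease with $e$ and hence stabilize. The reduced echelon basis of the stable subspace has entries in every $K_e$, and thus in $E$. Consequently \eqref{eq:count} also bounds $h^0(Z,L^m)$ for $m\gg0$, and $\dim Z\leq r$.

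For the reverse inequality, let $z$ be a transcendence basis of $K/E$. Since $K_e\supseteq EK^{p^e}$, we have
\[
p^{r_0+\cdots+r_{e-1}}=[K:K_e]\leq[K:E(z)]\,p^{e\dim Z}
\]
for all $e$. Hence $\dim Z=r$. Comparing leading terms in \eqref{eq:count} now shows that the positive integer $(L|_Z)^r$ is less than $\theta/\prod_i\beta_i$. Therefore all $\beta_i=1$, which means that $r_e=r$ for all $e$. Taking $i=r$ in \eqref{eq:growth} gives $\mu^-(\cG_e)\geq p^e/2$.

Each $K_e$ is separably closed in $K$, so the same holds for $E$, and $Z$ is geometrically irreducible. The multiplicity of $Z_{\overline E}$ at its generic point is a power of $p$ dividing $(L|_Z)^r<\theta<p$. Thus $K/E$ is separable and $Z$ is geometrically integral. Finally, $[K:EK^{p^e}]=p^{er}=[K:K_e]$.
\end{proof}

\subsection{\texorpdfstring{$Z$}{Z} is birationally bounded over \texorpdfstring{$E$}{E}}
Elements of the trace space $V_m$ may have poles along fibers, so we cannot treat them as global sections. The next definition measures the cost of these poles.

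\begin{definition}
Let $V$ be a nonzero finite-dimensional $E$-space of rational sections of a rank one bundle $\cM$ on $X$. Let $\cV_e\subseteq\pi_{e*}\cM$ be the subbundle with generic fiber $K_eV$. We say that $V$ has \emph{height at most $h$} if $\mu^-(\cV_e)\geq\deg\cM-h$ for all $e$.
\end{definition}

By \ref{S2}, the space $E\cdot H^0(X,L^m)$ has height at most $m\lambda$ whenever it is nonzero. By \ref{S2} and \ref{S3}, if $V$ and $V'$ have heights at most $h$ and $h'$, then their product has height at most $h+h'$.

\begin{lemma}\label{lem:height}
If $V$ has height at most $h$, then at least half of the elements $b\in\Gamma(V)$ satisfy $|b|\leq4h$. In particular, $\dim_EV\leq2(1+4h)^r$.
\end{lemma}

\begin{proof}
Take $e$ so large that $|b|<p^e$ for all $b\in\Gamma(V)$. Since $K_e=EK^{p^e}$, a rational trivialization of $\cM$ identifies the generic fiber of $\pi_e^*\pi_{e*}\cM$ with
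\[
K\otimes_{K_e}K=K[u_1,\dots,u_r]/(u_1^{p^e},\dots,u_r^{p^e}).
\]
Truncated expansion embeds $K\otimes_EV$ in this ring as the generic fiber of $\pi_e^*\cV_e$. The steps of the filtration \eqref{eq:filtration} are spanned by monomials. The monomial $u^c$ has index $d=(d_j)$, where $d_j$ is the sum of the $j$th base $p$ digits of $c_1,\dots,c_r$. Its total degree is therefore $\|d\|:=\sum_jd_jp^j$. By Proposition~\ref{prop:algebraic}, the quotient with index $d$ has $\mu^+\leq\deg\cM-\|d\|/2$.

Choose a basis $v_1,\dots,v_N$ of $K\otimes_EV$ adapted both to this filtration and to the filtration by multiplicity. Let $d^{(i)}$ be the index of the quotient in which $v_i$ has nonzero class. Then $v_i$ involves a monomial of degree $\|d^{(i)}\|$, so $\mult v_i\leq\|d^{(i)}\|$. Using the induced filtration of $\pi_e^*\cV_e$, we obtain
\[
N(\deg\cM-h)\leq\deg\cV_e\leq\sum_{i=1}^N\bigl(\deg\cM-\tfrac12\|d^{(i)}\|\bigr).
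\]
Hence $\sum_{b\in\Gamma(V)}|b|=\sum_i\mult v_i\leq2hN$, and both claims follow.
\end{proof}

\begin{lemma}\label{lem:traceheight}
If $V_m\neq0$, then it is finite-dimensional of height at most $m\lambda+2n\theta$.
\end{lemma}

\begin{proof}
Let $q=p^j$ and $s\in H^0(X,\omega_X\otimes L^{qm})$. The $E$-space $\Tr^j(Es)$ is finite-dimensional because $[E:E^q]<\infty$. Fix $e$ and put $W_i=Y_{e+i}^{1/p^i}$, so that there are morphisms
\[
\varphi\colon W_j\longrightarrow W_{j-1}\longrightarrow\cdots\longrightarrow W_0=Y_e.
\]
The morphism $W_{i+1}\to W_i$ is obtained from $Y_{e+i+1}\to Y_{e+i}^p$ by taking $p^{i+1}$th roots. By \eqref{eq:Q} and the sentence following \eqref{eq:ekedahl}, it is the quotient by a foliation with slopes at most $2\theta/p^{i+1}$. Applying \eqref{eq:filtration} and \ref{S1} to $\varphi$ gives
\[
\mu^-(\varphi_*\cO_{W_j})\geq-\sum_{i\geq0}n(p-1)\frac{2\theta}{p^{i+1}}=-2n\theta.
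\]
Consider the $\cO_{Y_e}$-linear map
\[
\varphi_*\cO_{W_j}\longrightarrow\pi_{e*}(\omega_X\otimes L^m),\qquad g^{1/q}\longmapsto\Tr^j(gs).
\]
Its generic image is $K_e\Tr^j(Es)$, because $K_{e+j}=EK_e^q$. Also $\deg(\omega_X\otimes L^m)\leq m\lambda$. By \ref{S2}, every nonzero finite sum of spaces of the form $\Tr^j(Es)$ therefore has height at most $m\lambda+2n\theta$. Lemma~\ref{lem:height} bounds the dimensions of these sums uniformly, so $V_m$ is one of them.
\end{proof}

\begin{proposition}\label{prop:model}
There are a bounded integer $c$ and a birational map over $E$ from $Z$ to a variety $Z'\subseteq\PP^c_E$ of degree at most $c$ with the following property. On the graph $\widetilde Z$ of this map, $cL-H$ and $cH-L$ are big, where $H$ is the hyperplane class.
\end{proposition}

\begin{proof}
Applying Lemma~\ref{lem:height} to $H^0(Z,L^m)$ as $m\to\infty$ shows that $\Delta(Z)\cap\{|b|\leq4\lambda\}$ has at least half the volume of $\Delta(Z)$. By Proposition~\ref{prop:birational}, there is a bounded $m$ for which $V_m$ defines a birational map from $Z$ onto a projective variety $Z'$. The dimension of $V_m$ is bounded by Lemmas~\ref{lem:height} and~\ref{lem:traceheight}.

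For $l\gg0$, Serre vanishing identifies $H^0(\widetilde Z,l(L+H))$ with the product $H^0(Z,L^l)\cdot V_m^l$. This space has height at most $lh$, where $h=(m+1)\lambda+2n\theta$. By Lemma~\ref{lem:height},
\[
(L+H)^r\leq v:=2\cdot r!\,(4h)^r.
\]
As $L$ and $H$ are nef, all products $L^iH^{r-i}$ are at most $v$. Moreover $L^r\geq1$ and $H^r\geq1$. Siu's criterion states that $A-B$ is big if $A$ and $B$ are nef and $A^r>rA^{r-1}B$; the proof in \cite[Theorem 2.2.15]{Laz04} works in any characteristic. Thus any integer $c>\max(rv,\dim V_m)$ suffices.
\end{proof}

\subsection{\texorpdfstring{$X$}{X} is separably uniruled}
We use the following theorem of Miyaoka and Mori \cite{MM86}, \cite[II.5.8]{Kol96}. Let $C$ be a smooth projective curve in the smooth locus of a projective $n$-fold $Y$ with $K_Y\cdot C<0$, and let $A$ be a nef divisor. Then every point of $C$ lies on a rational curve $R$ with $A\cdot R\leq2n(A\cdot C)/(-K_Y\cdot C)$.

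\begin{lemma}\label{lem:curves}
The variety $Z_{\overline E}$ has a dominant family of rational curves of $L$-degree at most $8n\lambda$.
\end{lemma}

\begin{proof}
Let $e\geq1$. The $p^e$th powers of the transition functions of $L$ define an ample line bundle $A$ on $Y_e$ with $\pi_e^*A=L^{p^e}$. We have $\deg A\leq p^e\lambda$ and $\deg T_{Y_e}\geq p^e/2-n^3\geq p^e/4$. Apply the theorem above to general complete intersection curves for a multiple of $A$. It shows that a general point $x\in Y_e$ lies on a rational curve $R$ with $A\cdot R\leq8n\lambda<p$.

Let $R'\subseteq X$ be the reduced preimage of $R$. Then $k(R)=k(R')^{p^i}$ for some $i\leq e$, so $R'$ is rational. The projection formula gives $p^{e-i}L\cdot R'=A\cdot R<p$. Hence $i=e$ and $L\cdot R'\leq8n\lambda$.

Write a finite set of generators of $E$ over $k$ as $g_\nu=s_\nu/s_0$, with $s_\nu,s_0\in H^0(X,L^l)$. Choose $e$ with $p^e>8n\lambda l$, and take $x$ with $s_0(x)\neq0$. Each $g_\nu$ lies in $K_e\cap\cO_{X,x}=\cO_{Y_e,x}$. Its restriction to $R'$ is therefore a $p^e$th power of degree at most $8n\lambda l$, and so it is constant.

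We have shown that a general point of $X$ lies on a rational curve of degree at most $8n\lambda$ contracted by the rational map $(g_\nu)$. Such curves form a constructible subset of a Hom scheme of finite type. Hence there are a variety $M$ and a dominant morphism $M\times\PP^1\to X$ parametrizing such curves, under which $E$ pulls back into $k(M)$. Passing to geometric generic fibers over $E$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $Z'$ and $c$ be as in Proposition~\ref{prop:model}. A general member $C$ of a dominant family of curves on $\widetilde Z_{\overline E}$ satisfies
\[
H\cdot C\leq c\,(L\cdot C)\qquad\text{and}\qquad L\cdot C\leq c\,(H\cdot C).
\]
By Lemma~\ref{lem:curves}, $Z'_{\overline E}$ has a dominant family of rational curves of degree at most $8n\lambda c$. If $p$ exceeds a bounded constant, then Lemma~\ref{lem:separable} gives a smooth $E$-variety $M_E$ and a dominant separable family $M_E\times\PP^1\to Z'$ of such curves. Their $L$-degree is generically at most $8n\lambda c^2$.

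The function field of $M_E$ is finitely generated over $k$, so it is the function field of a smooth $k$-variety $M$. The separable extension $K\subseteq k(M\times\PP^1)$ defines a rational map $M\times\PP^1\dashrightarrow X$. Its indeterminacy locus has codimension at least two, so it becomes a morphism after we shrink $M$. This is the required family.

Suppose that $X$ is smooth. Separability implies that $f^*T_X$ is generically generated by global sections for a general member $f$ of the family, so $f$ is free. For a Fano variety we take $L=\omega_X^{-1}$ and $a=1$.
\end{proof}

\section{The case of Picard number one}\label{sec:one}

In this section $X$ is a smooth Fano variety of Picard number one and dimension $n\geq2$, and $L=\omega_X^{-1}$. Degrees of curves are taken with respect to $L$, and \emph{bounded} means bounded in terms of $n$. We assume that $p$ is sufficiently large in terms of $n$. By Theorem~\ref{thmA}, $X$ contains a free curve of bounded degree $d$. Parts (a) and (b) of Theorem~\ref{thmB} assert that certain schemes locally of finite type over $k$ are nonempty, so in proving them we may assume that $k$ is uncountable.

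\subsection{\texorpdfstring{$X$}{X} is birationally bounded}
The next two statements are characteristic-free forms of arguments from \cite{Nad91,Cam91}; see also \cite[IV.4.14]{Kol96}.

\begin{lemma}\label{lem:product}
Let $f\colon\PP^1\to X$ be free of degree $d$, and let $0\neq s\in H^0(X,L^m)$. The multiplicities of $s$ at any two points of $f(\PP^1)$ differ by at most $md$.
\end{lemma}

\begin{proof}
Let $j$ be the least of these multiplicities. The $j$-jet of $s$ pulls back to a nonzero section of $f^*(\Sym^j\Omega_X\otimes L^m)$, which is a sum of line bundles of degree at most $md$. The local coefficients of this section are Hasse derivatives of $s$ of order $j$. So it vanishes to order at least $\mult_{f(t)}s-j$ at each $t\in\PP^1$.
\end{proof}

\begin{lemma}\label{lem:chain}
A very general point of $X$ is joined to a general point by a chain of at most $n$ free curves of degree $d$.
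\end{lemma}

\begin{proof}
Let $V$ be a component of the smooth scheme of free morphisms of degree $d$. The evaluation $\ev\colon V\times\PP^1\to X$ is smooth, with open image $U$. Call a subset of $U$ \emph{invariant} if it contains every curve of $V$ that meets it. Since $\ev$ is open, the closure in $U$ of a union of invariant sets is invariant. No closed invariant set has dimension $n-1$. Indeed, its closure in $X$ would contain an ample divisor, so it would meet, and hence contain, every curve of $V$.

We claim that a very general point lies on no irreducible closed invariant set other than $U$. Invariance is a constructible condition on the Hilbert scheme, which is a countable union of schemes of finite type. If the claim failed, there would be an irreducible family of proper invariant subvarieties with dense union. Cutting its base by a general hyperplane lowers the dimension of the union by at most one. Repeating this, we would reach a union of dimension $n-1$, which is impossible.

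Let $x$ be very general and put $\Sigma_0=\{x\}$. Suppose that $\Sigma_i\subsetneq U$ is an irreducible closed set containing $x$. It is not invariant, so some component $A$ of $\ev^{-1}(\Sigma_i)$ is strictly contained in $A'=\overline{\operatorname{pr}_V(A)}\times\PP^1$. Let $\Sigma_{i+1}$ be the closure of $\ev(A')$ in $U$. By smoothness of $\ev$, the set $A$ dominates $\Sigma_i$ and
\[
\operatorname{codim}\Sigma_{i+1}\leq\operatorname{codim}A'<\operatorname{codim}A=\operatorname{codim}\Sigma_i.
\]
Thus $\Sigma_{i+1}\supsetneq\Sigma_i$, and a general point of $\Sigma_{i+1}$ lies on a curve of $V$ through a general point of $\Sigma_i$. We reach $U$ in at most $n$ steps.
\end{proof}

\begin{proposition}\label{prop:volume}
There are bounded positive integers $l$ and $w$ such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item $L^n\leq(nd)^n$, and $|L^l|$ defines a birational map.
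\item $T_X\otimes L^w$ is generated by global sections on a dense open set $U_0$.
\item Two general points of $X$ lie on a rational curve of degree at most $nd$.
\item $X$ contains a very free curve of bounded degree.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:product} and~\ref{lem:chain}, nonzero sections of $L^m$ have multiplicity at most $ndm$ at a very general point. The same then holds at the tautological point of $X_K$. Hence $\Delta(X)\subseteq\{|b|\leq nd\}$, which gives the bound on $L^n$. Proposition~\ref{prop:birational} with $E=k$ completes the proof of (a), since in this case $V_m\subseteq H^0(X,L^{m-1})$.

For $s_0,s\in H^0(X,L^l)$ with $s_0\neq0$, the forms $s_0^2\,\mathrm d(s/s_0)$ generate $\Omega_X\otimes L^{2l}$ generically. Taking $(n-1)$st exterior powers gives (b) with $w=2l(n-1)-1$. A chain of free curves can be smoothed \cite[II.7.6]{Kol96}, so (c) follows from Lemma~\ref{lem:chain}.

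The image $X'$ of the map defined by $|L^l|$ has bounded degree, and hence spans a projective space of bounded dimension. By (c) and Lemma~\ref{lem:separable}, it has a family of rational curves of bounded degree whose two-point evaluation is dominant and separable. On the graph of $X\dashrightarrow X'$, the hyperplane class $H$ satisfies $H^n\geq1$ and $H^{n-1}L\leq l^{n-1}L^n$. Siu's criterion shows that $cH-L$ is big for a bounded $c$. So a general member $f$ of the family has bounded degree on $X$. By separability, $H^0(f^*T_X)$ surjects onto the sum of two general fibers of $f^*T_X$, and therefore $f$ is very free.
\end{proof}

\subsection{Very free curves pass through every point}
We next adapt the smoothing of combs from \cite{KMM92} and \cite[II.7]{Kol96}. In characteristic zero, the smoothed curve is free as soon as it passes through a general point. Here a second smoothing is required, and Proposition~\ref{prop:volume}(b) bounds the number of teeth it uses.

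\begin{lemma}\label{lem:comb}
Let $f\colon\PP^1\to X$ be nonconstant, with $\dim_{[f]}\Hom(\PP^1,X)\leq h<m$. Let $y_0,\dots,y_m\in\PP^1$ be distinct. For $1\leq i\leq m$, let $f_i$ be a very free curve through $f(y_i)$ which meets a given open set $U$. Then there is a nonconstant $g\colon\PP^1\to X$ through $f(y_0)$ which meets $U$ and has degree at most $\deg f+\sum\deg f_i$. If $H^1(f^*T_X(m-h-2))=0$, then $g$ can be taken very free.
\end{lemma}

\begin{proof}
Blow up $\PP^1\times\A^m$ along the disjoint subvarieties $\{y_i\}\times\{t_i=0\}$, with exceptional divisors $G_i$. This gives a flat family of curves over $\A^m$. Its central fiber is a comb, which $f$ and the $f_i$ map to $X$. By \cite[II.1.7]{Kol96}, the relative Hom scheme of maps sending $y_0$ to $f(y_0)$ has dimension at least $\deg f+\sum\deg f_i+m$ at this map. Since the $f_i$ are free, its fiber over the origin has dimension at most $h+\sum\deg f_i$ there. Some component through this map therefore has image of dimension at least $m-h$ in $\A^m$.

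We can thus find a one-parameter deformation for which $I=\{i:t_i\not\equiv0\}$ has at least $m-h$ elements. After discarding the teeth outside $I$, we have a smoothing of the subcomb with teeth $I$. Let $g$ be its general member, which has the first set of properties.

Now twist the pullback of $T_X$ by $\cO(\sum_{i\in I}G_i-2y_0)$. The result restricts to $f^*T_X(|I|-2)$ on the handle, to the globally generated bundles $f_i^*T_X(-1)$ on the teeth, and to $g^*T_X(-2)$ on the general member. Under the last hypothesis it has no $H^1$ on the subcomb. By semicontinuity $H^1(g^*T_X(-2))=0$, so $g$ is very free.
\end{proof}

\begin{proposition}\label{prop:everywhere}
There is a bounded integer $t$ such that every closed point of $X$ lies on a very free curve of degree at most $t$.
\end{proposition}

\begin{proof}
Let $U(e)$ be the open set covered by very free curves of degree at most $e$. By Proposition~\ref{prop:volume}(d), we can choose $x_0\in U(e_0)$ with $e_0$ bounded. Let $x\neq x_0$. Specializing Proposition~\ref{prop:volume}(c), we find points $x_0,x_1,\dots,x_s=x$ in which consecutive points are distinct and are joined by rational curves, of total degree at most $nd$. In particular $s\leq nd$. Choose such a chain with least total degree and, subject to that, with $s$ maximal.

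Each link $f$ satisfies $\dim_{[f]}\Hom(\PP^1,X)\leq2n+1$. Otherwise it moves in a family of dimension at least two with its two marked points fixed. Bend and break \cite[Proposition 3.2]{Deb01} then replaces it by a connected nonintegral rational cycle of the same degree through those points, contrary to our choice.

It now suffices to show that if $x_{i-1}\in U(e)$ with $e$ bounded, then $x_i\in U(e')$ with $e'$ bounded. Let $f$ be the link joining these points. All but finitely many of its points lie in $U(e)$. The deformations of a very free curve with one point fixed cover a dense subset of $X$, so we may attach to $f$ a total of $2n+2$ very free teeth of degree at most $e$, each meeting $U_0\cap U(e)$. Lemma~\ref{lem:comb} gives a curve $g$ through $x_i$ which has bounded degree and meets $U_0\cap U(e)$.

By Proposition~\ref{prop:volume}(b), each line bundle summand of $g^*T_X$ has degree at least $-w\deg g$. These degrees add up to $\deg g$, so they are bounded in absolute value. The same is then true of $h^0(g^*T_X)$, which is at least $\dim_{[g]}\Hom(\PP^1,X)$. We apply Lemma~\ref{lem:comb} to $g$, with a sufficiently large but bounded number of teeth of degree at most $e$. This gives a very free curve of bounded degree through $x_i$.
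\end{proof}

\subsection{\texorpdfstring{$X$}{X} lies in a bounded family}
We use the trace once more, this time at an arbitrary closed point.

\begin{lemma}\label{lem:multiplicity}
There are bounded integers $c$ and $m_1$ such that, for every $m\geq m_1$ and every closed point $x\in X$, some member of $|L^m|$ has multiplicity at most $c$ at $x$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:everywhere}, irreducible curves of degree at most $t$ through $x$ cover a dense subset of $X$. Intersecting divisors with them shows that $\Delta_x\subseteq\{|b|\leq t\}$. Put $m_1=m_1(n,t)$. By \eqref{eq:lattice}, there is a lattice point $b$ in the interior of $m_1\Delta_x$. Since $\Delta_x$ is convex and contains the origin, $b$ is also interior to $(m+1)\Delta_x$.

For $q=p^j\gg0$, there is therefore a section of $L^{q(m+1)-1}=\omega_X\otimes L^{q(m+1)}$ with leading exponent $qb-\one$. Its image under $\Tr^j$ is a section of $\omega_X\otimes L^{m+1}=L^m$ whose expansion contains the exponent $b-\one$. We may take $c=m_1t$.
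\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The case $n=1$ is clear, and for $n\geq2$ part (a) is Proposition~\ref{prop:everywhere}.

For (b), let $l$ be as in Proposition~\ref{prop:volume}, and let $c$ and $m_1$ be as in Lemma~\ref{lem:multiplicity}. Choose a bounded integer $N>\max(m_1,2c(nd)^n)$, and let $\Lambda$ be the moving part of $|L^{lN}|$. It maps $X$ birationally onto a variety of bounded degree. The moving part of $|L^l|$ has positive intersection with $L^{n-1}$, so $\Lambda\cdot L^{n-1}\geq N>2cL^n$. As $X$ has Picard number one, both $K_X+\frac1{2c}\Lambda$ and $K_X+\frac1c\Lambda$ are ample.

By Lemma~\ref{lem:multiplicity}, $\Lambda$ has multiplicity at most $c$ everywhere. This implies that $(X,\frac1c\Lambda)$ is canonical. Indeed, every exceptional divisor over $X$ is reached by repeatedly localizing at the generic point of its center and blowing up the closed point \cite[Lemma 2.45]{KM98}. The multiplicity of the strict transform of $\Lambda$ does not increase in this process. Each center has codimension at least two, so each blowup contributes a nonnegative discrepancy. Lemma~\ref{lem:canonical} now gives (b).

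For (c) we return to the original field $k$. By (b), $X$ is a $k$-point of a scheme $S$ of finite type over $\Z$, depending only on $n$, which parametrizes smooth projective varieties. After inverting finitely many primes, $S_{\mathrm{red}}$ is a finite union of locally closed subschemes smooth over $\Z$. For large $p$ the point $[X]$ therefore lifts to $W(k)$. The vanishing theorem follows from \cite[Corollaire 2.8]{DI87} once $p\geq n$.
\end{proof}

\end{document}
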